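\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Matrix Kloosterman sums and spectral fluctuations]{Matrix Kloosterman sums and spectral fluctuations on ${\rm SL}(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We determine all correlations of the multiplicities of closed flats on arithmetic quotients of ${\rm SL}_n(\RR)$. For compact quotients attached to division algebras of prime degree, we deduce a central limit theorem for the joint spectrum and an asymptotic formula for its form factor. On ${\rm SL}(3)$ we pass the range of the diagonal approximation and find a new order of magnitude, governed by matrix Kloosterman sums.
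\end{abstract}

\maketitle

\section{Introduction}

\subsection{Multiplicities of closed flats} The eigenvalues of an arithmetic hyperbolic surface are expected to fluctuate like a Poisson process, and not like the eigenvalues of a random matrix \cite{Sa1}. The reason is that the lengths of its closed geodesics have exponentially large multiplicities. Luo and Sarnak \cite{LS} turned this into a lower bound for the number variance. For the modular surface, Bogomolny, Leyvraz and Schmit \cite{BLS} predicted the pair correlation of the multiplicities, and Peter \cite{Pe} proved their formula. From it Rudnick \cite{Ru} obtained the variance and the Gaussian distribution of the number of eigenvalues in short windows.

In this paper we solve the corresponding problems for ${\rm SL}(n)$. In higher rank, closed geodesics are replaced with closed flats. The mean value of their multiplicities is the subject of the prime geodesic theorems in \cite{De, DGS}. To the best of our knowledge, neither their second moment nor any variance or limit law for the spectrum has been available for a simple group of rank at least two.

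Let $n \geq 3$ and $r = n-1$. Let $B$ be either ${\rm Mat}_n(\QQ)$ or, if $n$ is prime, a central division algebra of degree $n$ over $\QQ$. Let $\OO$ be a maximal order in $B$. A superscript $1$ denotes the elements of reduced norm one. For $a = (a_1, \ldots, a_r)$ put
$$f_a(x) = x^n - a_1x^{n-1} + a_2 x^{n-2} - \ldots + (-1)^n, \qquad \Delta(a) = {\rm disc}(f_a),$$
and write $c(g) = a$ if $g$ has reduced characteristic polynomial $f_a$. The image under $c$ of the Haar probability measure on $\OO_p^1$ has a density $\beta_p$ on $\ZZ_p^r$, which is locally constant where $\Delta \neq 0$. For $a \in \ZZ^r$ we define
$$\beta(a) = \lim_{y \to \infty} \prod_{p \leq y} \beta_p(a)$$
if $f_a$ is irreducible, and $\beta(a) = 0$ otherwise. Products of this kind go back to Gekeler \cite{Ge} and Frenkel--Langlands--Ng\^o \cite{FLN}, and they are the normalized multiplicities in question. For instance, if $B = {\rm Mat}_n(\QQ)$ and $f_a$ is irreducible of signature $(r_1, r_2)$, then
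\begin{equation}\label{classno}
\sum_{\gamma} \frac{R(\gamma)}{w(\gamma)} = \frac{|\Delta(a)|^{1/2}}{2^{r_1}(2\pi)^{r_2}}\, \beta(a).
\end{equation}
Here $\gamma$ runs over the ${\rm GL}_n(\ZZ)$-conjugacy classes of integer matrices with characteristic polynomial $f_a$, and $R(\gamma)$, $w(\gamma)$ are the regulator and the number of roots of unity of the order that centralizes $\gamma$.

By an \emph{$(X, \theta)$-box} we mean a product of $r$ intervals of integers in $[-X, X]$, each of length at least $X^{\theta}$.

\begin{theorem}\label{thm1} Let $m \in \NN$ and $0 < \theta \leq 1$. There exists $\delta > 0$ such that
$$\frac{1}{|\mathcal{B}|} \sum_{a \in \mathcal{B}} \prod_{i=1}^m \beta(a + h_i) = \prod_p \int_{\ZZ_p^r} \prod_{i=1}^m \beta_p(x + h_i)\, dx + O(X^{-\delta})$$
uniformly for all $(X, \theta)$-boxes $\mathcal{B}$ and all $h_1, \ldots, h_m \in \ZZ^r \cap [-X, X]^r$.
\end{theorem}

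This extends Peter's theorem to every degree and every order of correlation, with a power saving in short boxes. As in \cite{Pe}, the point is to approximate $\beta$ by periodic functions. In place of explicit formulas for quadratic orders we use a uniform bound of Cluckers--Glazer--Hendel \cite{CGH} for the densities $\beta_p$. Work of Lemke Oliver--Thorner--Zaman \cite{LTZ} allows us to dispense with Artin's conjecture. We denote the mean square of $\beta$ by
$$\kappa = \prod_p \int_{\ZZ_p^r} \beta_p(x)^2 dx.$$

\subsection{Fluctuations of the spectrum} For the applications let $n$ be an odd prime and $B$ a division algebra. Then $\Gamma = \OO^1$ is a torsion-free cocompact lattice in $G = {\rm SL}_n(\RR)$. Let $\fa = \{H \in \RR^n : H_1 + \ldots + H_n = 0\}$, with the standard inner product and the measure $dH = dH_1 \cdots dH_r$. Let $\mathcal{W} = S_n$ be the Weyl group, $\fa^+$ the chamber $H_1 > \ldots > H_n$, and $\rho = (\frac{n-1}{2}, \ldots, \frac{1-n}{2})$. We write $\widehat{\phi}(t) = \int_{\fa} \phi(H) e^{i\langle t, H\rangle} dH$.

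The joint eigenfunctions on $\Gamma \backslash G/{\rm SO}(n)$ have spectral parameters $t_j \in \fa_{\mathbb{C}}/\mathcal{W}$, normalized so that the constant function has parameter $i\rho$. We take the real (that is, tempered) parameters in the closure of $\fa^+$. Their mean density \cite{DKV} is the Plancherel measure times the volume,
$$d\mu(t) = C_{\Gamma} \prod_{i < l} (t^{(i)} - t^{(l)}) \tanh\Bigl(\frac{\pi}{2}(t^{(i)} - t^{(l)})\Bigr) dt, \qquad t = (t^{(1)}, \ldots, t^{(n)}).$$
For $\phi \in C_c^{\infty}(\fa)$ we study the deviation from the mean
$$\mathcal{N}(\tau; \phi) = \sum_{t_j \text{ real}} \widehat{\phi}(t_j - \tau) - \int_{\fa^+} \widehat{\phi}(t - \tau)\, d\mu(t).$$
Fix a smooth probability density $\omega$ with compact support in $\fa^+$. We choose $\tau$ at random such that $\tau/T$ has density $\omega$, write $\EE$ for the expectation, and let $T \to \infty$. We first count eigenvalues in a window of diameter $1/L$.

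\begin{theorem}\label{thm2} Let $\phi_0$ be a smooth, real, radial function on $\fa$ whose support is the unit ball. Put $\phi_L(H) = L^{-r}\phi_0(H/L)$, so that $\widehat{\phi}_L(t) = \widehat{\phi}_0(Lt)$, and
$$\sigma_L^2 = \frac{n!\, \kappa}{(2L)^r} \int_{\fa^+} \phi_0(H)^2 e^{L\langle \rho, H\rangle} dH.$$
If $L \to \infty$ and $L = o(\log T)$, then $\mathcal{N}(\tau; \phi_L)/\sigma_L$ converges in distribution, and with all moments, to a standard Gaussian.
\end{theorem}

The range of $L$ is the same as in Rudnick's theorem for ${\rm SL}_2(\ZZ)$. To reach frequencies of size $\log T$ we consider the form factor. Fix $0 \neq \psi \in C_c^{\infty}(\fa)$, and for $Y \in \fa^+$ put
$$\mathcal{F}(T, Y) = \EE\, \bigl|\mathcal{N}(\tau; \psi(\,\cdot\, - Y))\bigr|^2.$$
This is the mean square of the centered exponential sum $\sum_j \widehat{\psi}(t_j - \tau) e^{i\langle t_j, Y\rangle}$. We write $X_i = \exp(Y_1 + \ldots + Y_i)$ for $1 \leq i \leq r$.

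\begin{theorem}\label{thm3} Let $\mathcal{C} \subseteq \fa^+ \cup \{0\}$ be a closed cone and $\varepsilon > 0$. Suppose that $Y \in \mathcal{C}$ tends to infinity, and that $X_i \leq T^{1-\varepsilon}$ and $e^{Y_i - Y_{i+1}} \leq T^{1-\varepsilon}$ for $1 \leq i \leq r$. Then
$$\mathcal{F}(T, Y) \sim \frac{\kappa}{2^r} X_1 \cdots X_r \int_{\fa} |\psi(H)|^2 e^{\langle \rho, H\rangle} dH.$$
\end{theorem}

\subsection{Beyond the diagonal} For a Poisson process with intensity $\mu$ the form factor has order $T^{n(n-1)/2}$. In rank one the analogue of Theorem \ref{thm3} reaches this level at $X_1 = T$, exactly where the diagonal terms in the trace formula cease to dominate; see \cite{BLS, Ru}, and \cite{Sa2} for an approach to the subsequent range through the Kuznetsov formula.

In rank two the two thresholds separate. Take $n = 3$ and $Y = \rho \log X$, so that $X_1 = X_2 = X$. Theorem \ref{thm3} gives $\mathcal{F} \asymp X^2$ for $X \leq T^{1-\varepsilon}$, and one might expect this to persist until the Poisson level $T^3$ is attained at $X = T^{3/2}$. This is false.

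\begin{theorem}\label{thm4} Let $n = 3$. There exists $\delta_0 > 0$ with the following property. If $X/T \to \infty$ and $X \leq T^{1+\delta_0}$, then
$$\mathcal{F}(T, \rho \log X) \sim \mathfrak{c}\, TX,$$
where $\mathfrak{c} > 0$ is the constant \eqref{constant}.
\end{theorem}

Thus the off-diagonal terms cancel the diagonal, and a smaller main term remains. It is built from the matrix Kloosterman sums
\begin{equation}\label{defS}
S(k_1, k_2; q) = \int_{\prod_p \OO_p^1} e\Bigl(\frac{k_1 \tr g + k_2 \tr g^{-1}}{q}\Bigr) dg,
\end{equation}
where $dg$ is the Haar probability measure. If $B$ splits at all primes dividing $q$, this is an average over ${\rm SL}_3(\ZZ/q\ZZ)$; see \cite{ET} for related sums over ${\rm GL}(n)$. The sums \eqref{defS} arise from Poisson summation in $a$, an idea used for ${\rm SL}(2)$ in \cite{BLS}, proposed in general in \cite{FLN}, and applied to the residual spectrum of ${\rm GL}(3)$ in \cite{DE}. They typically have size $q^{-2}$, whereas square-root cancellation would give $q^{-4}$, and this exponent is responsible for the order $TX$. In Section \ref{kloo} we recombine their local factors into a global phase and compute their mean square over the modulus.

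The law $TX$ would meet the Poisson level at $X = T^2$. We do not prove that it persists so far, since our $\delta_0$ is small.\\

A word on \textbf{notation}. Outside Theorem \ref{thm3} and its proof, $\varepsilon$ is an arbitrarily small positive number. The letter $c$ in an exponent denotes a positive constant. Both may change from line to line. Implied constants may depend on $B$ and on all data declared fixed. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$.

\section{Decomposition of the multiplicities}

In this section and the next, $B$ may be split or not.

\subsection{Local densities} Let $a \in \ZZ_p^r$ with $\Delta(a) \neq 0$. Let $K_p = \QQ_p[x]/(f_a)$, let $d$ be the discriminant of its maximal order $\OO_{K_p}$, and let $L_p(s) = \zeta_{K_p}(s)/\zeta_p(s)$ be the quotient of the local zeta factors. Weyl's integration formula (cf.\ \cite[Section 3]{FLN}) gives
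\begin{equation}\label{weyl}
\beta_p(a) = L_p(1)\, |\Delta(a)/d|_p^{1/2}\, I_p(a), \qquad I_p(a) = \int_{B_p^{\times}/K_p^{\times}} \mathbf{1}_{\OO_p}(g\gamma g^{-1})\, dg.
\end{equation}
Here $\gamma$ is the image of $x$ under an embedding $K_p \to B_p$, the groups $\OO_p^{\times}$ and $\OO_{K_p}^{\times}$ have volume one, and $I_p(a) = 0$ if there is no embedding. To check the normalization, use self-dual measures on $B_p$ and $K_p$. Then conjugation has Jacobian $|\Delta|_p$, the map from $K_p$ to the coefficients of the characteristic polynomial has Jacobian $|\Delta|_p^{1/2}$, and $\OO_{K_p}^{\times}$ has volume $|d|_p^{1/2}/\zeta_{K_p}(1)$. Fixing the norm contributes a factor $1 - 1/p$.

If $a \in \ZZ^r$ and $K = \QQ[x]/(f_a)$ is a field, the class number formula now yields
\begin{equation}\label{global}
\frac{h_KR_K}{w_K} \prod_p I_p(a) = \frac{|\Delta(a)|^{1/2}}{2^{r_1}(2\pi)^{r_2}}\, \beta(a).
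\end{equation}
For split $B$ this is \eqref{classno}, by the correspondence between matrices and ideal classes.

Let $\beta_{p, j}(a)$ be the mean of $\beta_p$ over $a + p^j\ZZ_p^r$, so that $\beta_{p, 0} = 1$. Define $b_q(a)$ multiplicatively in $q$ by
$$b_{p^j} = \beta_{p, j} - \beta_{p, j-1} \qquad (j \geq 1).$$
Then $b_q$ is a linear combination of the additive characters of exact order $q$.

\begin{lemma}\label{local} {\rm a)} We have $\beta_p(a) = 1 + O(1/p)$ for $\Delta(a) \neq 0$, and $b_{p^j}(a) \ll 1/p$ for all $a$ and $j$.

{\rm b)} If $v = v_p(\Delta(a)) < \infty$, then $\beta_p$ is constant on $a + p^{2v+1}\ZZ_p^r$. In particular, $b_{p^j}(a) = 0$ for $j > 2v+1$.

{\rm c)} If $B$ splits at $p$ and $p \nmid \Delta(a)$, then $\beta_p(a) = L_p(1)$.
\end{lemma}

\textbf{Proof.} a) Suppose that $B$ splits at $p$. The fibers of $c : {\rm SL}_n \to \mathbb{A}^r$ are fibers of the characteristic polynomial map on ${\rm Mat}_n$. In characteristic zero this map is flat with normal fibers \cite{Kos}. The nilpotent cone has rational singularities \cite{He}, and by homogeneity and \cite{El} so has every fiber. Under these hypotheses \cite[Theorem A]{CGH} asserts that
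$$\frac{\#\{g \in {\rm SL}_n(\ZZ/p^j\ZZ) : c(g) = a\}}{p^{j(n^2 - n)}} = \frac{\#\{g \in {\rm SL}_n(\ZZ/p\ZZ) : c(g) = a\}}{p^{n^2-n}} + O\Bigl(\frac{1}{p}\Bigr)$$
uniformly in $p$, $j$ and $a$. The right hand side is $1 + O(1/p)$ by Reiner's formula \cite{Re}. Since $|{\rm SL}_n(\ZZ/p^j\ZZ)| = p^{j(n^2-1)}(1 + O(p^{-2}))$, the claim follows.

At each of the finitely many other primes $B_p$ is a division algebra, and $\OO_p$ is invariant under conjugation. Hence
\begin{equation}\label{ramified}
I_p(a) = \begin{cases} \text{the residue degree of } K_p, & K_p \text{ a field},\\ 0, & \text{otherwise},\end{cases}
\end{equation}
and $\beta_p \leq n$.

b) Let $R = \ZZ_p[x]/(f_a)$ and $\tilde{a} \equiv a$ (mod $p^{2v+1}$). The element $f_a'(x)$ has norm $\pm\Delta(a)$, so it divides $p^v$ in $R$. Therefore $f'_{\tilde{a}}(x)$ is a unit multiple of $f'_a(x)$, and $f_{\tilde{a}}(x) \in p f'_{\tilde{a}}(x)^2R$. By Hensel's lemma $f_{\tilde{a}}$ has a root in $x + pR$. This root generates $R$, so $R \cong \ZZ_p[x]/(f_{\tilde{a}})$. The right hand side of \eqref{weyl} depends only on the isomorphism class of $R$.

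c) In this case $R = \OO_{K_p}$ and $I_p(a) = 1$. \hfill $\square$\\

As a polynomial in $a_1$, the discriminant has degree $n$ and leading coefficient $\pm(n-1)^{n-1}$. Indeed, as $a_1 \to \infty$, one root of $f_a$ is asymptotic to $a_1$ and the others to the solutions of $a_1x^{n-1} = (-1)^n$. By the standard bound for polynomial congruences \cite{Kon} we have, uniformly in $a_2, \ldots, a_r$,
\begin{equation}\label{congr}
\#\{a_1 \ ({\rm mod}\ \ell) : \ell \mid \Delta(a)\} \ll \ell^{1 - 1/n}.
\end{equation}

\subsection{The global approximation} Fix a smooth function $V : [0, \infty) \to [0, 1]$ that equals $1$ on $[0, 1/2]$ and $0$ on $[1, \infty)$. Its Mellin transform $\widetilde{V}$ is holomorphic except for a simple pole at $0$ with residue $1$. We choose $V$ such that $\widetilde{V}(s) \ll \exp(-|\Im s|^{1/2})$ in vertical strips away from the pole. Put
$$\beta^Z(a) = \sum_q b_q(a) V(q/Z).$$
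For $a \in [-X, X]^r$ and $Z \leq X$ we have
\begin{equation}\label{trivial}
\beta(a) \ll X^{\varepsilon}, \qquad \sum_{q \leq Z} \|b_q\|_{\infty} \ll X^{\varepsilon}.
\end{equation}
The first bound follows from Lemma \ref{local} and ${\rm res}_{s=1}\zeta_K(s) \ll (\log X)^{r}$, the second from Lemma \ref{local}a) and Rankin's trick.

We need the following weak form of the main result of \cite{LTZ}, applied to the group $S_n$ and its standard representation, which is faithful and irreducible.

\begin{lemma}\label{artin} For every $\varepsilon > 0$ there exists $0 < \sigma_0 < 1/2$ with the following property. For all but $O(D^{\varepsilon})$ fields $K$ of degree $n$ with Galois group $S_n$ and absolute discriminant at most $D$, the function $\zeta_K(s)/\zeta(s)$ is holomorphic and non-zero in $\Re s > 1 - \sigma_0$, $|\Im s| \leq (\log D)^4$.
\end{lemma}

(The region in \cite{LTZ} is expressed in terms of the discriminant of the individual field. Fields whose discriminant is below a small power of $D$ can be included among the exceptions by \cite{Sc}.)

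We shall also use that
\begin{equation}\label{units}
\text{a field of degree $n$ contains $O((\log X)^r)$ units with all conjugates $\ll X$},
\end{equation}
uniformly in the field. This holds because the number of units whose logarithmic embedding lies in a given unit ball is bounded in terms of $n$.

\begin{prop}\label{approx} Let $0 < \eta, \theta \leq 1$. There exists $\delta > 0$ such that for every $(X, \theta)$-box $\mathcal{B}$ and $X^{\eta} \leq Z \leq X$ we have
$$\sum_{a \in \mathcal{B}} |\beta(a) - \beta^Z(a)|^2 \ll X^{-\delta} |\mathcal{B}|.$$
\end{prop}

\textbf{Proof.} Put $\eta_0 = \min(\eta, \theta)/6$ and $J = \lceil 16n^2/\theta \rceil$. For large $X$ we have $|\Delta(a)| \leq X^{2n}$ on $\mathcal{B}$. By \eqref{trivial} we may discard sets of size $O(X^{-c}|\mathcal{B}|)$, and we discard three.

(i) The points for which $f_a$ does not have Galois group $S_n$. The generic polynomial $f_a$ has this group, so these points form a thin set. By the large sieve \cite[Section 3.4]{Se}, which is invariant under translations, their proportion in any cube of side $X^{\theta}$ is $O(X^{-\theta/2}\log X)$.

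(ii) The points for which $K = \QQ[x]/(f_a)$ is exceptional in Lemma \ref{artin} with $D = X^{2n}$ and $\varepsilon = \theta/(4n)$. By \eqref{units} there are $O(X^{\theta/2}(\log X)^r)$ of them.

(iii) The remaining points for which
$$\ell(a) := \prod_{p^v \| \Delta(a), \ v \geq J} p^v > X^{\eta_0}.$$
Each prime $p \mid \ell(a)$ satisfies $p^{2n} \leq X^{\theta/4}$. Build up $\ell(a)$ in steps, multiplying by $p^{2n}$ when a prime is first used and by $p$ thereafter. In this way we find a $2n$-full divisor $\ell$ of $\Delta(a)$ with $X^{\eta_0} < \ell \leq X^{\theta}$. There are $O(y^{1/(2n)})$ integers up to $y$ that are $2n$-full. Hence by \eqref{congr} the proportion of such points is $O(X^{-\eta_0/(2n)})$.

Now let $a$ be any other point of $\mathcal{B}$. Put $L = \zeta_K/\zeta$ and $\sigma = \min(\sigma_0/4, 1/(2J+1))$, and write
$$\sum_q \frac{b_q(a)}{q^s} = L(1+s) E(s) \qquad (\Re s > 0).$$
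Consider the Euler factors of $E$ in $\Re s \geq -\sigma$, with $v = v_p(\Delta(a))$. By Lemma \ref{local} they are $1 + O(p^{2\sigma - 2})$ if $v = 0$ and $B$ splits at $p$. They are $O(1)$ whenever $v < J$, and $O(vp^{3v\sigma})$ if $v \geq J$. So $E$ is holomorphic in this half-plane, and
$$E(s) \ll X^{3\eta_0\sigma + \varepsilon}, \qquad L(1)E(0) = \beta(a).$$

Let $U = (\log X)^3$. Both $\zeta_K$ and $\zeta$ have $O(\log X)$ zeros in a unit disc at height $O(U)$. Subtracting the local partial fraction expansions of their logarithmic derivatives and using Lemma \ref{artin}, we obtain $L'/L(s) \ll \log X$ for $\Re s \geq 1 - \sigma_0/2$, $|\Im s| \leq 2U$. The same bound follows for $\log L(s)$. Apply the three circles theorem with center $3 + it$ and radii $1$, $2 + \sigma_0/4$, $2 + \sigma_0/2$. This gives $\log L(s) \ll (\log X)^{1-c}$, and hence $L(s) \ll X^{\varepsilon}$, for $\Re s \geq 1 - \sigma$, $|\Im s| \leq U$.

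By Mellin inversion,
$$\beta^Z(a) = \frac{1}{2\pi i}\int_{(\sigma)} L(1+s)E(s) \widetilde{V}(s) Z^s ds,$$
and $L(1+s)E(s) \ll 1$ on this line by Lemma \ref{local}a). We move the portion $|\Im s| \leq U$ to $\Re s = -\sigma$. By the decay of $\widetilde{V}$ we obtain
$$\beta^Z(a) = \beta(a) + O(X^{3\eta_0\sigma + \varepsilon}Z^{-\sigma}) = \beta(a) + O(X^{-\eta\sigma/3}),$$
as required. \hfill $\square$

\section{Proof of Theorem \ref{thm1}}

Let $Z = X^{\theta/(2m)}$. The translates $\mathcal{B} + h_i$ are $(2X, \theta/2)$-boxes. By Proposition \ref{approx}, \eqref{trivial} and the Cauchy--Schwarz inequality we may therefore replace each $\beta$ with $\beta^Z$. For $q_1, \ldots, q_m \leq Z$ the product $\prod_i b_{q_i}(a + h_i)$ has period at most $X^{\theta/2}$. Hence the average in question equals
\begin{equation}\label{series}
\sum_{q_1, \ldots, q_m} \mathcal{I}(q_1, \ldots, q_m) \prod_{i=1}^m V(q_i/Z) + O(X^{-c}),
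\end{equation}
where $\mathcal{I}$ is the mean of that product over a full period.

The function $\mathcal{I}$ is multiplicative. Let $j = \max j_i \geq 1$. Then $\mathcal{I}(p^{j_1}, \ldots, p^{j_m})$ vanishes if only one $j_i$ is non-zero. Otherwise it is $O(p^{-2 - (j-1)/(2n)})$ by Lemma \ref{local} and \eqref{congr}, because $b_{p^j}$ is supported on $v_p(\Delta) \geq (j-1)/2$. With $\sigma = 1/(4mn)$ we infer
$$\sum_{q_1, \ldots, q_m} |\mathcal{I}(q_1, \ldots, q_m)| (q_1 \cdots q_m)^{\sigma} \leq \prod_p \bigl(1 + O(p^{-3/2})\bigr) \ll 1.$$
Thus the cut-off in \eqref{series} can be removed with an error $O(Z^{-\sigma})$. Since $\sum_{j \geq 0} b_{p^j} = \beta_p$ almost everywhere, with bounded partial sums, the completed series is the Euler product in the theorem. \hfill $\square$

\section{Matrix Kloosterman sums}\label{kloo}

In this section $n = 3$, so that $c(g) = (\tr g, \tr g^{-1})$. We write $k = (k_1, k_2)$. By \eqref{defS} and the definition of $b_q$,
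\begin{equation}\label{fourier}
b_q(a) = \sum_{\substack{k \ ({\rm mod}\ q)\\ (k_1, k_2, q) = 1}} S(k; q)\, e\Bigl(-\frac{k \cdot a}{q}\Bigr).
\end{equation}
For coprime $q_0$, $q_1$ the Chinese Remainder Theorem gives
\begin{equation}\label{twisted}
S(k; q_0q_1) = S(\overline{q_1}k; q_0)\, S(\overline{q_0}k; q_1).
\end{equation}

\subsection{Local evaluation}

\begin{lemma}\label{kloolocal} Suppose that $p \nmid (k_1, k_2)$. Then $S(k; p^j) \ll jp^{-2j}$ for $j \geq 1$. If $B$ splits at $p$, then
$$p^2S(k; p) = \delta_{p \nmid k_1k_2}\, e\Bigl(-\frac{k_1^2\overline{k_2} + k_2^2\overline{k_1}}{p}\Bigr) + O\Bigl(\frac{1}{p}\Bigr).$$
\end{lemma}

\textbf{Proof.} Suppose first that $B$ splits at $p$. Replacing $g$ with $g^{-1}$ if necessary, we may assume $p \nmid k_2$. Write
$$g = \begin{pmatrix} A & u\\ v & d\end{pmatrix}$$
with a $2 \times 2$ block $A$, and let $A^{\#}$ be the adjugate of $A$. The last row of $g^{-1}$ is $(-vA^{\#}, \det A)$. Multiplying $g$ on the right by $\left(\begin{smallmatrix} I & z\\ 0 & 1\end{smallmatrix}\right)$ leaves $A$ and $v$ unchanged, and adds $v(k_1I + k_2A^{\#})z$ to $k_1\tr g + k_2 \tr g^{-1}$. Averaging over $z \in \ZZ_p^2$, we may therefore restrict \eqref{defS} to
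\begin{equation}\label{cond}
v(k_1I + k_2A^{\#}) \equiv 0 \pmod{p^j}.
\end{equation}
The pair $(A, v)$ is uniformly distributed among the $3 \times 2$ matrices of rank two modulo $p$, so it has bounded density on $\ZZ_p^6$. For a vector $v$ of valuation $i \leq j$, condition \eqref{cond} holds for a proportion $p^{-2(j-i)}$ of all $A$. The vectors of valuation at least $i$ have measure $p^{-2i}$. This proves the first claim.

Now let $j = 1$, work in ${\rm SL}_3(\mathbb{F}_p)$, and put $x = k_1\overline{k_2}$. If $v \neq 0$, then \eqref{cond} says that $vA^{\#} = -xv$. Let $y$ be the other eigenvalue of $A^{\#}$. Then $\tr A = y - x$, $\det A = -xy$, and
$$1 = \det g = d\det A - vA^{\#}u = x(vu - dy).$$
In particular $x \neq 0$. Since $\tr g^{-1} = \det A + d \tr A - vu$, we find
$$x \tr g + \tr g^{-1} = -x^2 + dy - vu = -x^2 - \overline{x},$$
so the phase is constant and has the stated value. For $x \neq 0$ there are $(p^2 - 1)p^4$ such matrices, out of $p^3(p^2-1)(p^3-1)$. This gives the main term.

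If $v = 0$, then $u$ is free, $\det A = \overline{d}$, and the phase is $(k_1 + k_2d)\tr A + k_1d + k_2\overline{d}$. There are $p^2 + O(p)$ matrices $A$ with given trace and determinant. Hence the sum over $A$ is $O(p^2)$, except for at most one value of $d$, where it is $O(p^3)$. These terms contribute $O(p^{-3})$ to $S(k; p)$.

Finally let $B_p$ be a division algebra; here constants may depend on $p$. If $f_a$ is irreducible over $\QQ_p$, any two of its roots have distance $\varrho(a) = |\Delta(a)|_p^{1/6}$. Suppose that $\varrho(a)^3 > p^{1-j}$ and $\tilde{a} \equiv a$ (mod $p^{j-1}$). For each root $\lambda$ of $f_a$ we have $|f_{\tilde{a}}(\lambda)|_p < \varrho(a)^3$, so some root of $f_{\tilde{a}}$ is closer to $\lambda$ than $\varrho(a)$. Thus $\varrho(\tilde{a}) = \varrho(a)$, and by Krasner's lemma the two polynomials define the same field. By \eqref{weyl} and \eqref{ramified}, $\beta_p$ is constant on the class of $a$ modulo $p^{j-1}$, and this class contributes nothing to $S(k; p^j)$.

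It follows that $|S(k; p^j)|$ is at most the measure of the set of $g \in \OO_p^1$ with $\varrho(c(g))^3 \leq p^{1-j}$. Such a $g$ is within $O(p^{-j/3})$ of the scalar $\frac{1}{3}\tr g$, and hence of a cube root of unity in $\QQ_p$. As $\OO_p^1$ has dimension $8$, the measure is $O(p^{-8j/3})$. \hfill $\square$

\subsection{The average over the modulus} By \eqref{twisted} and Lemma \ref{kloolocal} we have $q^2|S(k; q)| \leq M(q)$ whenever $(k_1, k_2, q) = 1$. Here $M \geq 1$ is a multiplicative function, independent of $k$, with $M(p) = 1 + O(1/p)$ and $M(p^j) \ll j$. Writing $M^4 = 1 * u$, we have $\sum_d |u(d)|/d < \infty$, and so
\begin{equation}\label{fourth}
\sum_{q \leq Q} M(q)^4 \ll Q.
\end{equation}
For $k \in \NN^2$ define
$$\mathcal{K}(k; q) = q^2 \sum_{\pm, \pm} S(\pm k_1, \pm k_2; q)$$
if $(k_1, k_2, q) = 1$, and $\mathcal{K}(k; q) = 0$ otherwise.

\begin{prop}\label{meansquare} For every $k \in \NN^2$ the limit
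$$\mathfrak{m}(k) = \lim_{Q \to \infty} \frac{1}{Q}\sum_{q \leq Q} |\mathcal{K}(k; q)|^2$$
exists. It is bounded uniformly in $k$, and it is positive if $k_1k_2$ is odd.
\end{prop}

\textbf{Proof.} Boundedness follows from \eqref{fourth}. Fix $k$, and let $y$ exceed $k_1k_2$ and all primes at which $B$ does not split. Write $q = q_0q_1$, where $q_0$ collects the prime factors up to $y$. Call $q$ \emph{good} if $q_1$ is squarefree and $\sum_{p \mid q_1} 1/p \leq y^{-1/2}$. The other integers have upper density $O(y^{-1/2})$.

The phase in Lemma \ref{kloolocal} is homogeneous of degree one in $k$. Hence for good $q$ the local phases at the primes $p \mid q_1$ combine to
$$e\Bigl(-\frac{(k_1^3 + k_2^3)\,\overline{q_0k_1k_2}}{q_1}\Bigr) = e\Bigl(\frac{(k_1^3 + k_2^3)\,\overline{q_1}}{q_0k_1k_2}\Bigr) + O_k\Bigl(\frac{1}{q}\Bigr),$$
where we used reciprocity. Therefore
\begin{equation}\label{recombine}
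q^2S(k; q) = q_0^2\, S(\overline{q_1}k; q_0)\, e\Bigl(\frac{(k_1^3 + k_2^3)\,\overline{q_1}}{q_0k_1k_2}\Bigr) + O_k\bigl(M(q)(y^{-1/2} + q^{-1})\bigr),
\end{equation}
and likewise for the other choices of signs.

Choose $y'$ so large that the integers with $q_0 > y'$ have density at most $y^{-1/2}$. On the complement of this set the main term in \eqref{recombine} is a periodic function of $q$, bounded by $M(q)$; we extend it by zero. By \eqref{fourth} and the Cauchy--Schwarz inequality, the excluded integers contribute $O(y^{-1/4})$ to the mean square of the difference. Letting $y \to \infty$, we see that $\mathcal{K}(k; \cdot)$ is a limit in mean square of periodic functions. Hence $\mathfrak{m}(k)$ exists.

For large $y$, the good integers with $q_0 = 1$ have lower density $\gg 1/\log y$. For these, summing over the signs gives
$$\mathcal{K}(k; q) = 4\cos\Bigl(\frac{2\pi k_1^2\overline{q}}{k_2}\Bigr)\cos\Bigl(\frac{2\pi k_2^2\overline{q}}{k_1}\Bigr) + O_k(y^{-1/2} + q^{-1}).$$
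If $k_1k_2$ is odd, the main term has absolute value at least $4/(k_1k_2)$. Taking $y$ large in terms of $k$, we obtain $\mathfrak{m}(k) > 0$. \hfill $\square$

\section{The trace formula}

From now on $n$ is an odd prime and $B$ is a division algebra.

\subsection{The geometric side} For $a \in \RR^r$ let $\lambda_1, \ldots, \lambda_n$ be the roots of $f_a$, ordered by decreasing absolute value, and put $H_a = (\log|\lambda_1|, \ldots, \log|\lambda_n|)$. Let $\mathcal{A}$ be the set of $a \in \ZZ^r$ for which $f_a$ is irreducible with only real roots. If $\lambda$ is a root of such a polynomial, then $-\lambda$ has norm $-1$ and is not a root of any of them. It follows that
\begin{equation}\label{distinct}
\text{the vectors $wH_a$ with $w \in \mathcal{W}$, $a \in \mathcal{A}$ are pairwise distinct.}
\end{equation}

Let $g \in C_c^{\infty}(\fa)$ be $\mathcal{W}$-invariant. Selberg's trace formula (see \cite{DKV}) takes the form
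\begin{equation}\label{trace}
\sum_j \widehat{g}(t_j) = \int_{\fa^+}\widehat{g}\, d\mu + \frac{1}{2^r}\sum_{a \in \mathcal{A}} \beta(a) g(H_a) + \sum_{a \not\in \mathcal{A}} \beta(a) \mathcal{J}_a(g).
\end{equation}
In the last sum $f_a$ is irreducible and has $s \geq 1$ pairs of complex roots, with arguments $\pm\vartheta_1, \ldots, \pm\vartheta_s$, where $0 < \vartheta_l < \pi$. Let $\alpha_l \in \fa$ be the difference of the two standard basis vectors that belong to the $l$-th pair. Then
\begin{equation}\label{elliptic}
\mathcal{J}_a(g) = C_s \int_{\RR^s} g\Bigl(H_a + \sum_{l=1}^s u_l\alpha_l\Bigr) \prod_{l=1}^s \frac{\sin\vartheta_l \cosh u_l}{\sinh^2u_l + \sin^2\vartheta_l}\, du
\end{equation}
with constants $C_s$.

We indicate how this form arises. Since $n$ is odd, strong approximation identifies $\Gamma\backslash G$ with $B^{\times}\RR_{>0}\backslash B_{\mathbb{A}}^{\times}/\prod_p\OO_p^{\times}$. Since $n$ is prime, every $\gamma \neq 1$ of norm one generates a field $K$ of degree $n$. Its conjugacy class in $B^{\times}$ is determined by $a = c(\gamma)$. An irreducible $f_a$ fails to occur only if $K$ does not embed into some $B_p$, and then $\beta(a) = 0$.

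The class of $\gamma$ contributes $h_KR_K\prod_pI_p(a)$ times the orbital integral of the spherical function on $G$ with Abel transform $g$. For real roots this integral, taken modulo $\exp\fa$, is $|\Delta(a)|^{-1/2}g(H_a)$. Then \eqref{global} with $w_K = 2$ gives the second term in \eqref{trace}. For complex roots one descends to the Levi subgroup with $s$ blocks of size two, and applies in each block the classical formula for elliptic orbital integrals \cite[Chapter 10]{Iw}. This gives \eqref{elliptic}.

\subsection{The test functions}

\begin{lemma}\label{geometric} Let $\tau \in T \cdot {\rm supp}(\omega)$, and let $\mathcal{C}$ be a fixed cone as in Theorem \ref{thm3}. Suppose that either

{\rm (i)} $\phi = \phi_L$ with $1 \leq L = o(\log T)$, or

{\rm (ii)} $\phi = \psi(\,\cdot\, - Y)$, where $Y \in \mathcal{C}$ is sufficiently large and $|Y| \ll \log T$.

\noindent Then, up to a negligible error,
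$$\mathcal{N}(\tau; \phi) = \frac{1}{2^r}\sum_{a \in \mathcal{A}} \beta(a) \sum_{w \in \mathcal{W}} \phi(wH_a)\, e^{-i\langle \tau, wH_a\rangle}.$$
In case {\rm (ii)} only $w = 1$ contributes.
\end{lemma}

\textbf{Proof.} We apply \eqref{trace} with $g(H) = \sum_w \phi(wH)e^{-i\langle\tau, wH\rangle}$, so that $\widehat{g}(t) = \sum_w\widehat{\phi}(wt - \tau)$. For $|\Im t| \leq |\rho|$ we have $\widehat{\phi}(t) \ll_A T^{O(1)}(1 + |\Re t|)^{-A}$, with an exponent of $T$ independent of $A$. The point $\tau$ has distance $\gg T$ from the walls. If $t_j$ is not real, then $\Re t_j$ lies on a wall, because $\overline{t_j} \in \mathcal{W}t_j$ by unitarity. As the spectrum has polynomial growth, the non-real $t_j$ are negligible, and so are the terms with $w \neq 1$ in $\widehat{g}$.

It remains to bound the last sum in \eqref{trace}. If $\mathcal{J}_a(g) \neq 0$, then $H_a$ is an orthogonal projection of a point in the support of $g$. Hence only $T^{O(1)}$ terms occur, and each has $\beta(a) \ll T^{\varepsilon}$. The $j$-th derivative of the first kernel in \eqref{elliptic} is
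$$\ll_j 1 + (|u_1| + \sin\vartheta_1)^{-j-1}.$$
In case (i) all roots are $\leq e^{O(L)}$ in absolute value and $|\Delta(a)| \geq 1$, so $\sin\vartheta_1 \geq e^{-O(L)} = T^{-o(1)}$. In case (ii) the support of $g$ is far from the walls, so $|u_1| \geq 1$. The phase is linear in $u_1$ with slope $\gg T$, and each of the other kernels has integral $\pi$. Repeated integration by parts in $u_1$ shows that $\mathcal{J}_a(g)$ is negligible. \hfill $\square$

\section{Roots and coefficients}\label{prep}

We need to pass between $a$ and $H_a$. Put $a_0 = a_n = 1$, and for $1 \leq i \leq r$ let
$$y_i = \frac{\lambda_{i+1}}{\lambda_i}, \qquad z_i = \frac{a_{i-1}a_{i+1}}{a_i^2}.$$
Expanding the elementary symmetric functions, we have
\begin{equation}\label{ay}
a_i = \lambda_1\cdots\lambda_i\,(1 + y_iP_i(y))
\end{equation}
with polynomials $P_i$ satisfying $P_i(0) = 1$. Hence $z_i/y_i$ is a rational function of $y$ with value $1$ at the origin. By the inverse function theorem,
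\begin{equation}\label{az}
\lambda_1\cdots\lambda_i = a_i\,(1 - z_iR_i(z))
\end{equation}
for small $z$, where $R_i$ is a convergent real power series with $R_i(0) = 1$. In particular, all roots are real if $z$ is small.

Let $Y \in \mathcal{C}$ be large. Then $\log X_i \asymp Y_i - Y_{i+1} \asymp |Y|$ and $X_1\cdots X_r = e^{\langle\rho, Y\rangle}$. By \eqref{ay} and \eqref{az}, the condition $H_a = Y + O(1)$ is equivalent to $|a_i| \asymp X_i$ for all $i$. In this range
\begin{equation}\label{logs}
|z_i| \asymp e^{Y_{i+1} - Y_i}, \qquad x_i(H_a) = \log|a_i| + O(|z_i|),
\end{equation}
where $x_i(H) = H_1 + \ldots + H_i$. Note that $dH = dx_1\cdots dx_r$ and $\langle\rho, H\rangle = x_1 + \ldots + x_r$.

\begin{lemma}\label{mean} Let $u$ be a function on $\fa$ with support in a fixed ball and bounded Lipschitz norm. Then for large $Y \in \mathcal{C}$ we have
$$\sum_{a \in \mathcal{A}}\beta(a)^2u(H_a - Y) = 2^r\kappa\, e^{\langle\rho, Y\rangle}\Bigl(\int_{\fa}u(H)e^{\langle\rho, H\rangle}dH + O(e^{-c|Y|})\Bigr).$$
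\end{lemma}

\textbf{Proof.} We cut the region $|a_i| \asymp X_i$ into boxes with sides $\asymp X_i^{1/2}$. By \eqref{logs}, the weight varies by $O(e^{-c|Y|})$ on each box. Theorem \ref{thm1} applies with some $\theta$ depending only on $\mathcal{C}$, and shows that $\beta^2$ has mean $\kappa + O(e^{-c|Y|})$ on each box. In each of the $2^r$ orthants we compare the resulting sum with an integral and substitute $|a_i| = X_ie^{x_i}$. \hfill $\square$

\section{The central limit theorem}

We now prove Theorem \ref{thm2} by the method of moments, as in \cite{Ru}. By Lemma \ref{geometric} we may replace $\mathcal{N}(\tau; \phi_L)$ with the trigonometric polynomial
$$P(\tau) = \frac{1}{(2L)^r}\sum_{a \in \mathcal{A}}\beta(a)\,\phi_0\Bigl(\frac{H_a}{L}\Bigr)\sum_{w \in \mathcal{W}}e^{-i\langle\tau, wH_a\rangle}.$$
It has $e^{O(L)}$ terms, and its coefficients are $O(e^{\varepsilon L})$ by \eqref{trivial}. We write $\mathfrak{M}$ for the constant term of a trigonometric polynomial.

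Fix $m \in \NN$. Each coordinate of a frequency of $P^m$ has the form $\log|\lambda|$, where $\lambda$ is a real algebraic unit of degree at most $n^m$ with conjugates bounded by $e^{O(L)}$. If $\lambda^2 \neq 1$, then $\lambda^2 - 1$ has norm at least $1$ in absolute value, so that $|\log|\lambda|| \geq e^{-O(L)} = T^{-o(1)}$. Since $\omega$ is smooth, $\EE P^m - \mathfrak{M}(P^m)$ is negligible.\\

\textbf{The variance.} By \eqref{distinct},
$$\mathfrak{M}(|P|^2) = \frac{n!}{(2L)^{2r}}\sum_{a \in \mathcal{A}}\beta(a)^2\phi_0\Bigl(\frac{H_a}{L}\Bigr)^2.$$
Choose a cone $\mathcal{C}$ with $\rho$ in its interior, and apply a smooth partition of unity on $\fa$ into pieces of bounded size with centers $Y$. We always have $a_i \ll e^{x_i(H_a)}$, so a piece contains $O(e^{\langle\rho, Y\rangle})$ of the points $H_a$. Hence the pieces with $Y \not\in \mathcal{C}$ or $|Y| \leq L/2$ contribute $O(e^{(|\rho| - c)L})$, and the same holds for the corresponding integrals. To the other pieces we apply Lemma \ref{mean}. This gives
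$$\mathfrak{M}(|P|^2) = \sigma_L^2 + O(e^{(|\rho| - c)L}).$$
As $\rho/|\rho|$ lies in the support of $\phi_0$, we have $\sigma_L^2 = e^{(|\rho| + o(1))L}$. Thus $\mathfrak{M}(|P|^2) \sim \sigma_L^2$.\\

\textbf{Independence.} For $a \in \mathcal{A}$ let $\mathcal{V}_a$ be the Galois module spanned by the roots of $f_a$ in the $\QQ$-vector space $\overline{\QQ}^{\times}\otimes\QQ$. It is a non-zero quotient of $\QQ^n/\QQ(1, \ldots, 1)$. The latter module is irreducible, because the Galois group of $f_a$ contains an $n$-cycle and the $n$-th cyclotomic polynomial is irreducible. So the two modules are isomorphic, and the isomorphism class of $\mathcal{V}_a$ determines the splitting field of $f_a$.

Write $P = \sum_{\mathcal{V}}P_{\mathcal{V}}$ according to the isomorphism class of $\mathcal{V}_a$. A splitting field has $O(1)$ subfields. Hence by \eqref{units} each $P_{\mathcal{V}}$ has $O(L^r)$ terms, and
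\begin{equation}\label{small}
\|P_{\mathcal{V}}\|_{\infty} \ll e^{\varepsilon L} = o(\sigma_L).
\end{equation}
Inverting the roots preserves $\mathcal{V}_a$ and $\beta(a)$, so $P_{\mathcal{V}}$ is real. Its constant term is zero.

Suppose that $\sum_{\mathcal{V}}\Xi_{\mathcal{V}} = 0$, where $\Xi_{\mathcal{V}}$ is a sum of frequencies of $P_{\mathcal{V}}$. A given coordinate of $\Xi_{\mathcal{V}}$ equals $\log|\lambda_{\mathcal{V}}|$, where $\lambda_{\mathcal{V}}$ is a real unit in the $\mathcal{V}$-isotypic component of $\overline{\QQ}^{\times}\otimes\QQ$. We have $\prod_{\mathcal{V}}\lambda_{\mathcal{V}} = \pm 1$. The sum of the isotypic components is direct, so each $\lambda_{\mathcal{V}}$ is a root of unity, and each $\Xi_{\mathcal{V}}$ vanishes. Therefore
$$\mathfrak{M}\Bigl(\prod_{\mathcal{V}}P_{\mathcal{V}}^{m_{\mathcal{V}}}\Bigr) = \prod_{\mathcal{V}}\mathfrak{M}\bigl(P_{\mathcal{V}}^{m_{\mathcal{V}}}\bigr).$$
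Thus the numbers $\mathfrak{M}(P^m)$ are the moments of a sum of independent, centered random variables that satisfy \eqref{small}. For $m \geq 3$ its $m$-th cumulant is $\ll_m \sigma_L^2\max_{\mathcal{V}}\|P_{\mathcal{V}}\|_{\infty}^{m-2} = o(\sigma_L^m)$. Hence the moments of $P/\sigma_L$ tend to those of a standard Gaussian. \hfill $\square$

\section{The form factor}

By Lemma \ref{geometric} we have to compute $\EE|F|^2$, where
$$F(\tau) = \frac{1}{2^r}\sum_{a \in \mathcal{A}}\beta(a)\,\psi(H_a - Y)\,e^{-i\langle\tau, H_a\rangle}.$$

\subsection{Proof of Theorem \ref{thm3}} We open the square. By Lemma \ref{mean} the diagonal terms give the asserted main term. A pair $a \neq a'$ is negligible unless
\begin{equation}\label{close}
|H_a - H_{a'}| \leq \eta := T^{\varepsilon/2 - 1}.
\end{equation}
In view of \eqref{trivial}, it suffices to show that there are $O(X_1\cdots X_r\, e^{-c|Y|})$ such pairs.

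Under \eqref{close}, the roots of $f_{a'}$ are $s_i\lambda_i(1 + O(\eta))$ with signs $s_i$ whose product is $1$. Let $a^s \in \RR^r$ be the coefficient vector with roots $s_i\lambda_i$. Then
$$a_i' = a_i^s + O(X_i\eta), \qquad X_i\eta \leq T^{-\varepsilon/2}.$$
So $a'$ is determined by $a$ and $s$, and the choice $s = (1, \ldots, 1)$ gives $a' = a$. Since $n$ is odd, every other $s$ has $s_i \neq s_{i+1}$ for some $i$. For this $i$, formula \eqref{ay} gives
$$\pm a_i^s = a_i - \Phi(a), \qquad \Phi(a) = 2a_iz_iR(z),$$
where $R$ is a convergent real power series with $R(0) = 1$. Thus $\Phi(a)$ is within $O(X_i\eta)$ of an integer.

Fix the other coordinates of $a$ and the sign of $a_i$, and put $\xi = e^{Y_{i+1} - Y_i}$. On the interval $|a_i| \asymp X_i$ we have $|\Phi| \asymp X_i\xi$ and $|\partial\Phi/\partial a_i| \asymp \xi$. The number of admissible $a_i$ is therefore
$$\ll (X_i\xi + 1)\Bigl(\frac{X_i\eta}{\xi} + 1\Bigr) = X_i\Bigl(X_i\eta + \xi + \frac{\eta}{\xi} + \frac{1}{X_i}\Bigr).$$
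By hypothesis $\eta/\xi \leq T^{-\varepsilon/2}$ and $|Y| \ll \log T$, so this is $O(X_ie^{-c|Y|})$. \hfill $\square$

\subsection{Proof of Theorem \ref{thm4}} Let $n = 3$ and $Y = \rho\log X$. We write $\psi$ as a function of the coordinates $x_1, x_2$ of Section \ref{prep}. We put $\nu_i = \tau_i - \tau_{i+1}$, so that $\langle\tau, H\rangle = \nu_1x_1 + \nu_2x_2$. We shall prove the theorem with
\begin{equation}\label{constant}
\mathfrak{c} = \frac{1}{32\pi}\sum_{k \in \NN^2}\frac{\mathfrak{m}(k)}{(k_1k_2)^2}\int_0^{\infty}\int_{\fa^+}\omega(\tau)\,\nu_1\nu_2\,\Bigl|\psi\Bigl(\log\frac{\nu_1t}{k_1}, \log\frac{\nu_2t}{k_2}\Bigr)\Bigr|^2d\tau\, dt.
\end{equation}
The double integral is $O(k_1)$ and vanishes unless $k_1 \asymp k_2$, so the series converges. The integral is positive when $k_1/k_2$ lies in a certain non-empty open set, and this set contains a quotient of odd integers. Hence $\mathfrak{c} > 0$ by Proposition \ref{meansquare}.

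Put $Q = X/T$ and $Z = X^{1/10}$, and assume $\delta_0 \leq 1/100$. By Section \ref{prep}, the function $\psi(H_a - Y)$ is smooth on $\RR^2$ and supported on $|a_1| \asymp |a_2| \asymp X$, where all roots are real. Since $\beta$ vanishes on reducible polynomials, the sum defining $F$ may be taken over $\ZZ^2$.\\

\textbf{Step 1: truncation.} Let $F^Z$ be this sum with $\beta^Z$ in place of $\beta$. Let $R \geq 1$. By \eqref{logs}, the condition $|H_a - H_{a'}| \leq R/T$ implies $|a_i| - |a_i'| \ll RQ$, which leaves $O(R^2Q^2)$ choices of $a'$ for each $a$. Opening the square and using the decay of the Fourier transform of $\omega$, we obtain the large sieve inequality
$$\EE\,\Bigl|\sum_{|a_1|, |a_2| \asymp X}u(a)e^{-i\langle\tau, H_a\rangle}\Bigr|^2 \ll Q^2\sum_a|u(a)|^2$$
for arbitrary $u(a)$. Proposition \ref{approx} now gives $\EE|F - F^Z|^2 \ll Q^2X^{2-\delta}$, with $\delta > 0$ independent of $\delta_0$. If $\delta_0 \leq \delta/6$, this is $o(X^2/Q) = o(TX)$. It remains to show that $\EE|F^Z|^2 \sim \mathfrak{c}TX$.\\

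\textbf{Step 2: Poisson summation.} By \eqref{fourier},
$$F^Z(\tau) = \frac{1}{4}\sum_qV\Bigl(\frac{q}{Z}\Bigr)\sum_{\substack{k \in \ZZ^2\\ (k_1, k_2, q) = 1}}S(k; q)\int_{\RR^2}\psi(H_a - Y)\,e^{-i\langle\tau, H_a\rangle}e\Bigl(-\frac{k\cdot a}{q}\Bigr)da.$$
Since $z_i \ll 1/X$, formula \eqref{az} shows that
$$\psi(H_a - Y)\,e^{-i\langle\tau, H_a\rangle} = |a_1|^{-i\nu_1}|a_2|^{-i\nu_2}\,\Psi(a, \tau),$$
where
$$\Psi(a, \tau) = \psi\Bigl(\log\frac{|a_1|}{X}, \log\frac{|a_2|}{X}\Bigr) + O\Bigl(\frac{1}{Q}\Bigr)$$
and all derivatives of $\Psi$ with respect to $a/X$ and $\tau/T$ are bounded.

The phase in the variable $a_i$ is $-\nu_i\log|a_i| - 2\pi k_ia_i/q$, with $\nu_i \asymp T$. Unless $|k_i|/q \asymp 1/Q$, each integration by parts saves a factor $T + X|k_i|/q$. Up to a negligible error we may thus restrict to
\begin{equation}\label{range}
q \asymp |k_1|Q \asymp |k_2|Q.
\end{equation}
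In this range we substitute $a_i = a_i^{\ast}u_i$, where $a_i^{\ast} = -\nu_iq/(2\pi k_i)$. The phase becomes $-\nu_i\log|a_i^{\ast}| + \nu_i(u_i - \log|u_i|)$, which has a single, non-degenerate critical point at $u_i = 1$. By stationary phase, the integral equals
$$\frac{q^2\sqrt{\nu_1\nu_2}}{2\pi|k_1k_2|}\,e^{i\Theta(\tau)}\,\Bigl|\frac{k_1}{q}\Bigr|^{i\nu_1}\Bigl|\frac{k_2}{q}\Bigr|^{i\nu_2}\,W_{k, q}(\tau)$$
up to a negligible error. Here $W_{k, q}(\tau) = \Psi(a^{\ast}, \tau) + O(1/T)$ has bounded derivatives with respect to $\tau/T$, and
$$\Theta(\tau) = \sum_{i=1}^2\Bigl(\nu_i - \nu_i\log\frac{\nu_i}{2\pi} + \frac{\pi}{4}\Bigr)$$
is independent of $k$ and $q$. The four sign choices of $k$ have the same oscillation, and we collect them. Up to a negligible error,
\begin{equation}\label{dual}
F^Z(\tau) = \frac{\sqrt{\nu_1\nu_2}}{8\pi}e^{i\Theta(\tau)}\sum_{k \in \NN^2}\sum_q\frac{V(q/Z)}{k_1k_2}\Bigl(\frac{k_1}{q}\Bigr)^{i\nu_1}\Bigl(\frac{k_2}{q}\Bigr)^{i\nu_2}U_{k, q}(\tau).
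\end{equation}
The sum is subject to \eqref{range} and $(k_1, k_2, q) = 1$. Moreover,
$$U_{k, q}(\tau) = \mathcal{K}(k; q)\,\psi\Bigl(\log\frac{\nu_1q}{2\pi k_1X}, \log\frac{\nu_2q}{2\pi k_2X}\Bigr) + O\Bigl(\frac{M(q)}{Q}\Bigr),$$
and all derivatives of $U_{k, q}$ with respect to $\tau/T$ are $O(M(q))$.\\

\textbf{Step 3: the mean square.} Distinct terms in \eqref{dual} belong to distinct points $k/q \in (0, 1)^2$ with denominator at most $Z$. Their logarithms differ by at least $Z^{-2} \geq T^{-1/2}$ in some coordinate. Integrating by parts in $\tau$, we see that all cross terms are negligible. Hence
$$\frac{\EE|F^Z|^2}{TX} = \frac{1}{64\pi^2}\sum_{k \in \NN^2}\frac{1}{(k_1k_2)^2}\cdot\frac{1}{Q}\sum_qV\Bigl(\frac{q}{Z}\Bigr)^2\,\EE\Bigl(\frac{\nu_1\nu_2}{T^2}|U_{k, q}|^2\Bigr) + o(1).$$
By \eqref{fourth} and \eqref{range}, the $k$-th term is $O(k_1^{-3})$ and vanishes unless $k_1 \asymp k_2$. By dominated convergence we may pass to the limit term by term.

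For fixed $k$ we have $q \ll Q = o(Z)$, so that eventually $V(q/Z) = 1$. The error term in $U_{k, q}$ contributes $O(1/Q)$. By Proposition \ref{meansquare} and partial summation, the normalized sum over $q$ tends to
$$\mathfrak{m}(k)\int_0^{\infty}\int_{\fa^+}\omega(\tau)\,\nu_1\nu_2\,\Bigl|\psi\Bigl(\log\frac{\nu_1t}{2\pi k_1}, \log\frac{\nu_2t}{2\pi k_2}\Bigr)\Bigr|^2d\tau\, dt.$$
Replacing $t$ with $2\pi t$, we arrive at \eqref{constant}. \hfill $\square$

\begin{thebibliography}{CGH}

\bibitem[BLS]{BLS} E. Bogomolny, F. Leyvraz, C. Schmit, \emph{Distribution of eigenvalues for the modular group}, Comm. Math. Phys. \textbf{176} (1996), 577--617.

\bibitem[CGH]{CGH} R. Cluckers, I. Glazer, Y. I. Hendel, \emph{A number theoretic characterization of $E$-smooth and (FRS) morphisms: estimates on the number of $\ZZ/p^k\ZZ$-points}, Algebra Number Theory \textbf{17} (2023); arXiv:2103.00282.

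\bibitem[De]{De} A. Deitmar, \emph{A prime geodesic theorem for higher rank spaces}, Geom. Funct. Anal. \textbf{14} (2004), 1238--1266.

\bibitem[DGS]{DGS} A. Deitmar, Y. Gon, P. Spilioti, \emph{A prime geodesic theorem for ${\rm SL}_3(\ZZ)$}, arXiv:1711.05361.

\bibitem[DE]{DE} T. Deng, M. Espinosa, \emph{Beyond endoscopy for ${\rm GL}(3, \QQ)$: isolation of the residual spectrum via Poisson summation}, arXiv:2603.21506.

\bibitem[DKV]{DKV} J. J. Duistermaat, J. A. C. Kolk, V. S. Varadarajan, \emph{Spectra of compact locally symmetric manifolds of negative curvature}, Invent. Math. \textbf{52} (1979), 27--93.

\bibitem[El]{El} R. Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. \textbf{47} (1978), 139--147.

\bibitem[ET]{ET} M. Erd\'elyi, \'A. T\'oth, \emph{Matrix Kloosterman sums}, Algebra Number Theory \textbf{18} (2024).

\bibitem[FLN]{FLN} E. Frenkel, R. Langlands, B. C. Ng\^o, \emph{Formule des traces et fonctorialit\'e: le d\'ebut d'un programme}, Ann. Sci. Math. Qu\'ebec \textbf{34} (2010), 199--243.

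\bibitem[Ge]{Ge} E.-U. Gekeler, \emph{Frobenius distributions of elliptic curves over finite prime fields}, Int. Math. Res. Not. (2003), 1999--2018.

\bibitem[He]{He} W. H. Hesselink, \emph{Cohomology and the resolution of the nilpotent variety}, Math. Ann. \textbf{223} (1976), 249--252.

\bibitem[Iw]{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem[Kon]{Kon} S. V. Konyagin, \emph{On the number of solutions of an $n$th degree congruence with one unknown}, Mat. Sb. \textbf{109} (1979), 171--187.

\bibitem[Kos]{Kos} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. \textbf{85} (1963), 327--404.

\bibitem[LTZ]{LTZ} R. J. Lemke Oliver, J. Thorner, A. Zaman, \emph{An approximate form of Artin's holomorphy conjecture and non-vanishing of $L$-functions}, Invent. Math. \textbf{235} (2024), 893--971.

\bibitem[LS]{LS} W. Luo, P. Sarnak, \emph{Number variance for arithmetic hyperbolic surfaces}, Comm. Math. Phys. \textbf{161} (1994), 419--432.

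\bibitem[Pe]{Pe} M. Peter, \emph{The correlation between multiplicities of closed geodesics on the modular surface}, Comm. Math. Phys. \textbf{225} (2002), 171--189.

\bibitem[Re]{Re} I. Reiner, \emph{On the number of matrices with given characteristic polynomial}, Illinois J. Math. \textbf{5} (1961), 324--329.

\bibitem[Ru]{Ru} Z. Rudnick, \emph{A central limit theorem for the spectrum of the modular domain}, Ann. Henri Poincar\'e \textbf{6} (2005), 863--883.

\bibitem[Sa1]{Sa1} P. Sarnak, \emph{Arithmetic quantum chaos}, Israel Math. Conf. Proc. \textbf{8} (1995), 183--236.

\bibitem[Sa2]{Sa2} P. Sarnak, \emph{Letter to Z. Rudnick}, 2002.

\bibitem[Sc]{Sc} W. M. Schmidt, \emph{Number fields of given degree and bounded discriminant}, Ast\'erisque \textbf{228} (1995), 189--195.

\bibitem[Se]{Se} J.-P. Serre, \emph{Topics in Galois theory}, Jones and Bartlett, 1992.

\end{thebibliography}

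\end{document}
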